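\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\med}{\operatorname{med}}
\newcommand{\hull}{\widehat C}

\title{Optimal Separators for Minor-Free and Induced-Minor-Free Graphs\\ in Deterministic Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a graph with $h$ vertices and $e$ edges, and let $\beta=h+e\log(h^2/e)$. We give a deterministic algorithm that, on a graph with $n$ vertices and $m$ edges, runs in $O(h^6(m+n))$ time and finds:
\begin{enumerate}
\item a balanced separator of the optimal size $O(h\sqrt n)$ if the graph is $K_h$-minor-free, and more generally of size $O(\sqrt{\beta n})$ if it is $H$-minor-free. Separators of size $O(h\sqrt n)$ were recently shown to exist, but no polynomial-time algorithm for them was known.
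\item a balanced separator of size $O(\sqrt{\beta m})$ if the graph is $H$-induced-minor-free. This bound is new even as an existence statement. The same algorithm finds separators of size $O(h\sqrt m)$ in region intersection graphs over $K_h$-minor-free graphs, without being given the regions.
\end{enumerate}
We prove that the bound $O(\sqrt{\beta m})$ is optimal up to a constant factor for all large $h$, all $e$ and all $m\ge\beta$. In particular, the logarithm in $\beta$ cannot be removed.
\end{abstract}

\section{Introduction}

A \emph{balanced separator} of an $n$-vertex graph is a set of vertices whose removal leaves components with at most $3n/4$ vertices each. A divide-and-conquer algorithm needs its separators to be both small and quick to find. For planar graphs, Lipton and Tarjan~\cite{LT79} achieved the best possible on both counts: size $O(\sqrt n)$ in linear time. For larger classes, these two goals have so far been reached only separately.

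\paragraph{Balanced separators of sparse graphs.}
Alon, Seymour, and Thomas~\cite{AST90} proved that $K_h$-minor-free graphs have balanced separators of size $O(h^{3/2}\sqrt n)$. They conjectured the bound $O(h\sqrt n)$, which $3$-regular expanders show to be best possible. Plotkin, Rao, and Smith~\cite{PRS94} obtained $O(h\sqrt{n\log n})$, and Le~\cite{Le26} obtained $O(h\sqrt{n\log h})$, both in polynomial time. The conjecture was recently proved by Conroy, Le, and Spalding-Jamieson~\cite{CLS26} and independently by Lin~\cite{Lin26}. Both proofs use optimal transport, averaged over all subsets of a family of $h$ sets, to find a short walk meeting every set of the family. Neither gives a polynomial-time algorithm.

Linear-time algorithms have given larger separators. Reed and Wood~\cite{RW09} obtained size $O_h(n^{2/3})$, and Bonnet, Korhonen, Le, Li, and Masa\v{r}\'ik~\cite{BKLLM25} obtained $O(h^{13}\sqrt n)$. The best known result is due to Le and Spalding-Jamieson~\cite{LS26}: size $O(h\log h\sqrt n)$ in expected time $O(h^7(m+n))$. Their size bound is the limit of methods based on flow-cut duality.

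\begin{question}\label{q1}
Can a balanced separator of size $O(h\sqrt n)$ be found in a $K_h$-minor-free graph in time $\mathrm{poly}(h)\cdot(m+n)$?
\end{question}

\paragraph{Balanced separators for dense graphs.}
Graphs that exclude $H$ as an \emph{induced} minor may contain large cliques, so their separators are measured against the number $m$ of edges. If $H$ has $h$ vertices and $e$ edges, Korhonen and Lokshtanov~\cite{KL24} proved the bound $O(\log n\sqrt{(h+e)m})$. Davies, Rz\k{a}\.zewski, Spalding-Jamieson, and Walczak~\cite{DRSW26} replaced $\log n$ by $\log h$, and Le and Spalding-Jamieson~\cite{LS26} attained that bound in expected time $O(h^7(m+n))$. This is again the limit of flow-cut duality. It is asked in~\cite{CLS26} whether short hitting walks can improve separators in settings such as this one.

\begin{question}\label{q2}
What is the correct dependence on $h$ and $e$ for $H$-induced-minor-free graphs, and can it be attained in linear time?
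\end{question}

\subsection{Our results}

We answer both questions. Logarithms are to base $2$, and all hidden constants are absolute. For a graph $H$ with $h$ vertices and $e$ edges, let
\[
\beta=\beta(h,e)=h+e\log(h^2/e),
\]
where the second term is $0$ if $e=0$. Note that $\beta=O(h^2)$.

\begin{theorem}\label{thm:minor}
There is a deterministic algorithm that, given $H$ and a graph $G$ with $n$ vertices and $m$ edges, returns in $O(h^6(m+n))$ time either a minor model of $H$ in $G$ or a balanced separator of size $O(\sqrt{\beta n})$. For $H=K_h$ this size is $O(h\sqrt n)$.
\end{theorem}

\begin{theorem}\label{thm:induced}
There is a deterministic algorithm that, given $H$ and a graph $G$ with $n\ge2$ vertices and $m$ edges, returns in $O(h^6(m+n))$ time either an induced minor model of $H$ in $G$ or a balanced separator of size $O(\sqrt{\beta m})$.
\end{theorem}

Theorem~\ref{thm:induced} improves the bound of~\cite{DRSW26,LS26} by a factor $\Omega(\sqrt{\log h})$ for every $H$, and by $\Omega(\log h)$ for dense $H$. One might hope for $O(\sqrt{(h+e)m})$, but that bound is false.

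\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that for all sufficiently large $h$ and all $0\le e\le\binom h2$, some graph $H$ with $h$ vertices and at most $e$ edges has the following properties, where $\beta=\beta(h,e)$.
\begin{enumerate}
\item For every $m\ge\beta$, there is an $H$-induced-minor-free graph with at most $m$ edges and no balanced separator of size at most $c\sqrt{\beta m}$.
\item There is an $H$-minor-free graph with $n=\Theta(\beta)$ vertices and no balanced separator of size at most $c\sqrt{\beta n}$.
\end{enumerate}
\end{theorem}

A \emph{region intersection graph} over $G_0$ is the intersection graph of a family of connected subsets of $V(G_0)$. When $G_0$ is $K_h$-minor-free, the best previous bound for such graphs was $O(h\log h\sqrt m)$~\cite{DRSW26}.

\begin{corollary}\label{cor:rig}
Let $G$ be a region intersection graph over a $K_h$-minor-free graph, with $n\ge2$ vertices and $m$ edges. Given only $G$ and $h$, a balanced separator of size $O(h\sqrt m)$ can be found deterministically in $O(h^6(m+n))$ time. This size is optimal for large $h$ and $m\ge h^2$.
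\end{corollary}

Table~\ref{tab} compares these results with earlier work. We leave two points open. We do not know the optimal bound for $H$-minor-free graphs when $H$ is sparse and $n$ is much larger than $\beta$. We also have no reason to think that the factor $h^6$ in the running time is optimal.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Class & Reference & Separator size & Running time\\
\midrule
$K_h$-minor-free & \cite{BKLLM25} & $O(h^{13}\sqrt n)$ & $O(h^{13}n)$\\
 & \cite{Le26} & $O(h\sqrt{n\log h})$ & polynomial\\
 & \cite{LS26} & $O(h\log h\sqrt n)$ & $O(h^7(m+n))$ expected\\
 & \cite{CLS26,Lin26} & $O(h\sqrt n)$ & existence\\
 & \textbf{This paper} & $O(h\sqrt n)$ & $O(h^6(m+n))$\\
\midrule
$H$-induced-minor-free & \cite{KL24} & $O(\log n\sqrt{(h+e)m})$ & polynomial\\
 & \cite{DRSW26} & $O(\log h\sqrt{(h+e)m})$ & polynomial\\
 & \cite{LS26} & $O(\log h\sqrt{(h+e)m})$ & $O(h^7(m+n))$ expected\\
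 & \textbf{This paper} & $\Theta\bigl(\sqrt{(h+e\log(h^2/e))m}\bigr)$ & $O(h^6(m+n))$\\
\bottomrule
\end{tabular}
\caption{Recent bounds for balanced separators.}\label{tab}
\end{table}

\subsection{Technical overview}

As in~\cite{AST90,PRS94}, we build a model of $H$ one branch set at a time, and we discard branch sets that lose contact with the bulk of the graph. Krivelevich and Nenadov~\cite{KN25} embed general graphs $H$ in expanders in a similar way. The usual form of this process may need a number of iterations that grows with $n$. We need three ingredients to make it both optimal and fast.

\paragraph{Step 1: Finding short walks.}
A new branch set has to reach many large target sets cheaply. The hitting walks of~\cite{CLS26,Lin26} do this, and we use their idea of averaging over subsets of the targets. In place of optimal transport we analyze the dynamic program of Held and Karp~\cite{HK62}. Each row of its table is a Lipschitz function on the graph, so it is either concentrated or has a sparse level cut. To keep the table small, we merge the targets into about $\log h$ groups, much as in color-coding~\cite{AYZ95}. Each walk then reaches about $\log h$ targets. It must also be attached to the branch set, at a cost proportional to $\log h$, which is only a constant per target.

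\paragraph{Step 2: Giving each branch set a large target.}
We first construct $O(\beta)$ \emph{narrow connectors}: rooted trees with $\Theta(n/\beta)$ terminals each, such that a short walk touches few root-to-terminal paths. They are analogues of the wide connectors of~\cite{LS26}, which have $3n/4$ terminals. A branch set that contains the root of a connector can be reached through any of its terminals. Each new branch set acquires many more terminals than it spoils, so only $O(h)$ branch sets are ever created.

\paragraph{Step 3: Finding the connectors.}
We find the connectors one by one as small balls, and we raise the vertex weights along each of them as in~\cite{BKLLM25,LS26}. To find one ball, we build a provisional family of connectors around large, well-separated cores and run Step~2 on it. If that run gives neither a separator nor a model, it exhibits a short walk that touches many root-to-terminal paths. Such a walk lies in a ball with many terminals.

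\section{Preliminaries}

We write $N[X]$ for the closed neighborhood of $X$. A vertex set is \emph{connected} if it is nonempty and induces a connected subgraph. Walks are often identified with their vertex sets.

We treat both theorems at once. Let $\Gamma(X)=X$ in the \emph{minor mode} and $\Gamma(X)=N[X]$ in the \emph{induced mode}. Sets $X$ and $Y$ \emph{touch} if $\Gamma(X)\cap Y\ne\varnothing$. This relation is symmetric. Let
\[
s=\sum_{v\in V}|\Gamma(v)|,
\]
so that $s=n$ in the minor mode and $s=n+2m$ in the induced mode. A \emph{model} of $H$ consists of disjoint connected sets, one per vertex of $H$, which are joined by an edge for adjacent vertices and do not touch for non-adjacent vertices. Depending on the mode, this is a minor model or an induced minor model. Our algorithm produces the following structure instead.

\begin{definition}
A \emph{scaffold} of $H$ consists of a linear order on $V(H)$, a connected set $C_u$ for each vertex $u$, and, for each edge $uv$ with $v<u$, a connected set $P_{uv}$ meeting both $C_u$ and $C_v$. The \emph{hull} of $u$ is $\hull_u=C_u\cup\bigcup_{v<u}P_{uv}$. We require, whenever $v<u$, that $\hull_v$ touches neither $C_u$ nor any $P_{uv'}$ with $v'\neq v$.
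\end{definition}

A \emph{pass} is any computation taking $O(m+n)$ time.

\begin{lemma}\label{lem:scaffold}
A scaffold of $H$ can be turned into a model of $H$ in $O(h^2)$ passes.
\end{lemma}
\begin{proof}
We construct sets $C_u\subseteq C'_u\subseteq\hull_u$ in order. For each earlier neighbor $v$ of $u$, follow a path in $P_{uv}$ from $C_u$ to $C_v$, and stop just before its first vertex in $C'_v$. Let $C_u'$ be the union of $C_u$ and these paths. It is connected, disjoint from the earlier sets, and adjacent to the sets of the earlier neighbors. If $u$ and $v$ are not adjacent, their hulls do not touch.
\end{proof}

We use positive integer vertex weights $w$ with $w(V)=O(s)$, and give the edge $uv$ the length $w(u)+w(v)$. Distances $d$ and balls $B(x,\rho)$ refer to these lengths, and a subscript names the subgraph in which they are taken. The vertex set of a walk with at least one edge has weight at most the length of the walk. Finite distances are at most $2w(V)$. Dial's algorithm~\cite{Dial69} computes shortest paths with integer lengths in time $O(m+n+D)$, where $D$ is the largest distance. Hence a shortest-path forest from a set of sources takes one pass.

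An integer function $f$ on the vertices of a subgraph is \emph{Lipschitz} if $|f(u)-f(v)|\le w(u)+w(v)$ for each of its edges $uv$. For $\tau\in\mathbb Z+\frac12$, the \emph{level cut} at $\tau$ is $S_\tau=\{v:|f(v)-\tau|\le w(v)\}$. The next fact is standard.

\begin{lemma}\label{lem:level}
After $S_\tau$ is removed from the subgraph, no component contains both a vertex with $f<\tau$ and a vertex with $f>\tau$. Given integers $\theta$ and $\lambda\ge1$, one pass finds $\tau\in(\theta,\theta+\lambda)$ with $|S_\tau|\le 2w(X)/\lambda$, where $X$ is the union of the level cuts in this interval.
\end{lemma}
\begin{proof}
If $f(u)<\tau<f(v)$ and $u,v\notin S_\tau$, then $f(v)-f(u)>w(u)+w(v)$, so $uv$ is not an edge. The interval contains $\lambda$ levels, and each vertex $v$ lies in only $2w(v)$ level cuts. We count these incidences and take the smallest cut.
\end{proof}

\section{Balanced Separators from Narrow Connectors}

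In this section and in Sections~\ref{sec:embed} and~\ref{sec:connector}, the graph $G=(V,E)$ is connected and the mode is arbitrary.

\subsection{Parameters}\label{sec:param}

\paragraph{Preparing $H$.}
If $e=0$, add a disjoint edge to $H$. This changes $\beta$ by a constant factor. Let $H$ have $h_1\le 2e$ non-isolated vertices, and let $d_0=\lceil e/h_1\rceil\le 2e/h_1$. Replace each non-isolated vertex $u$ by a path on $\lceil\deg(u)/d_0\rceil$ vertices, each of which inherits at most $d_0$ of the edges at $u$. A model of the new graph gives a model of $H$ in either mode.

The new graph has $h'\le 3h_1$ non-isolated vertices and maximum degree $\Delta\le d_0+2\le 6e/h_1$. Thus $h'\Delta\le18e\le 9h^2$. Since $x\log(36h^2/x)$ is increasing for $x\le9h^2$,
\begin{equation}\label{eq:beta}
h'\Delta\log(4h'/\Delta)\le h'\Delta\log\frac{36h^2}{h'\Delta}\le 18e\log(2h^2/e)=O(\beta).
\end{equation}
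From now on $H$ is the new graph and $h$ is its number of vertices, which has at most tripled. We keep the original value of $\beta$. Set
\[
k=\lceil\log h\rceil,\qquad r=\lceil16\Delta\log(4h'/\Delta)+h/h'\rceil,\qquad M=4rh'.
\]
By~\eqref{eq:beta}, $M=O(\beta)=O(h^2)$. Since $1\le\Delta\le h'$, we have $\log(4h')\le\Delta\log(4h'/\Delta)\le2h'$. It follows that
\[
r\ge16\Delta,\qquad r\ge k,\qquad r=O(h),\qquad M\ge4h.
\]

\paragraph{Scales and weights.}
Let $C_1\ge4$ be an absolute integer constant, to be fixed in Section~\ref{sec:embed}. Set
\[
\ell=\Bigl\lfloor\frac{\sqrt{s/M}}{2000\,C_1}\Bigr\rfloor,\qquad L=C_1\ell,\qquad a=\Bigl\lfloor\frac n{1000M}\Bigr\rfloor,\qquad\gamma=10^{-5}.
\]
A \emph{weak separator} is a set of $O(\sqrt{Ms})$ vertices whose removal leaves components with at most $(1-\gamma)n$ vertices. If $\ell=0$ or $a=0$, then $n=O(M)$ and $V$ is a weak separator. So we assume $\ell,a\ge1$. Then $n/2000\le Ma\le n/1000$, and both $s/\ell$ and $ML$ are $O(\sqrt{Ms})$.

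Let $w_0(v)=|\Gamma(v)|+\lceil s/n\rceil$, so that $w_0(V)\le3s$. An integer weight function $w$ is \emph{admissible} if $w\ge w_0$ and $w(V)\le5s$. In that case every $X\subseteq V$ satisfies $w(X)\ge|\Gamma(X)|$ and $w(X)\ge|X|s/n$. A vertex is \emph{heavy} if its weight exceeds $\ell$. There are at most $5s/\ell$ heavy vertices.

\subsection{Connector systems}

A \emph{connector} is a rooted tree in $G$ together with a set of its vertices, called \emph{terminals}. The \emph{spoke} $Q_z$ of a terminal $z$ is the tree path from $z$ to the root.

\begin{definition}\label{def:system}
A \emph{connector system} consists of an admissible $w$, a number $b\in\{a,100a\}$, a set $S_0$ of at most $15s/\ell$ vertices that contains all heavy vertices, and $M$ connectors. Let $U_0$ be the largest component of $G-S_0$. We require that:
\begin{enumerate}
\item the terminal sets are disjoint, have size at most $b$ each, and have total size at least $\frac{31}{32}Mb$;
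\item $|\Gamma(Q_z)\cap U_0|\le11L$ for every terminal $z$.
\end{enumerate}
An \emph{obstruction} is either
\begin{itemize}
\item a walk in $G[U_0]$ of length at most $L$ that touches $Q_z$ for more than $b/100$ terminals $z\in U_0$, or
\item the spoke of a terminal in $U_0$ that touches $Q_z$ for more than $b/100$ terminals $z\in U_0$ of other connectors.
\end{itemize}
\end{definition}

The trees of different connectors may overlap. We defer the proofs of the next two lemmas to Sections~\ref{sec:embed} and~\ref{sec:connector}.

\begin{lemma}\label{lem:embed}
Given a connector system, a deterministic algorithm \textsc{Embed} finds in $O(h^4)$ passes a scaffold of $H$, a weak separator, or an obstruction.
\end{lemma}

\begin{lemma}\label{lem:connector}
Given an admissible $w$ and a set $Y\subseteq V$ with $|Y|\ge0.99n$, a deterministic algorithm \textsc{FindConnector}$(w,Y)$ finds in $O(h^4)$ passes a scaffold of $H$, a weak separator, or a connector that has exactly $a$ terminals, all in $Y$, and whose spokes each have weight at most $11L$.
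\end{lemma}

\subsection{The algorithm}

For a connector with a set $Z_j$ of $a$ terminals, define its \emph{load vector} $p_j$, as in~\cite{LS26}, and its \emph{touching load} $\hat p_j$ by
\[
p_j(v)=\frac{|\{z\in Z_j:v\in Q_z\}|}{a},\qquad \hat p_j(v)=\sum_{u\in\Gamma(v)}p_j(u).
\]
A set $P$ touches at most $a\,\hat p_j(P)$ spokes of this connector, where $\hat p_j(P)=\sum_{v\in P}\hat p_j(v)$. Let
\[
\kappa=10^5L,\qquad w_j=w_0+\Bigl\lceil\kappa\sum_{i<j}\hat p_i\Bigr\rceil\quad(1\le j\le M+1).
\]

\begin{algorithm}[H]
\caption{\textsc{SeparatorOrScaffold}$(G,H)$}\label{alg}
\begin{algorithmic}[1]
\For{$j=1,\dots,M$}
\State run \textsc{FindConnector}$(w_j,\,V\setminus(Z_1\cup\dots\cup Z_{j-1}))$
\State if it returns a scaffold or a weak separator, \Return that output
\State let $Z_j$ be the terminal set of the returned connector, and compute $p_j$ and $\hat p_j$
\EndFor
\State discard each terminal $z\in Z_j$ with $c(z):=\sum_{i\ne j}\hat p_i(Q_z)>1/100$\label{line:discard}
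\State $w\gets w_{M+1}$; \ $b\gets a$; \ $S_0\gets$ the heavy vertices for $w$
\State \Return the output of \textsc{Embed} on this connector system
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:core}
Algorithm~\ref{alg} returns a scaffold of $H$ or a weak separator in $O(h^6)$ passes.
\end{theorem}
\begin{proof}
Each connector found satisfies
\[
\hat p_j(V)=\frac1a\sum_{z\in Z_j}\sum_{u\in Q_z}|\Gamma(u)|\le\frac1a\sum_{z\in Z_j}w_j(Q_z)\le11L.
\]
So by induction $w_j(V)\le3s+n+11\kappa ML\le5s$, using $ML^2\le s/(4\cdot10^6)$. Thus every $w_j$ is admissible. At most $Ma\le n/1000$ vertices are terminals, so Lemma~\ref{lem:connector} applies in every round.

Suppose that all $M$ rounds finish. For each $j$,
\[
\sum_{i<j}\langle\hat p_i,p_j\rangle\le\frac{\langle w_j,p_j\rangle}{\kappa}=\frac1{\kappa a}\sum_{z\in Z_j}w_j(Q_z)\le\frac{11}{10^5}.
\]
Since touching is symmetric, $\langle\hat p_i,p_j\rangle=\langle\hat p_j,p_i\rangle$. The average of $c(z)$ over the $Ma$ terminals is therefore $\frac1M\sum_{i\neq j}\langle\hat p_i,p_j\rangle\le22/10^5$. By Markov's inequality, line~\ref{line:discard} discards a fraction at most $0.022<1/32$ of the terminals. Also $|\Gamma(Q_z)|\le w_j(Q_z)\le11L$ for $z\in Z_j$. So we have a connector system.

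This system has no obstruction. A walk of length at most $L$ in $G[U_0]$ has weight at most $L$, so it touches at most $aL/\kappa<a/100$ spokes. The spoke of a remaining terminal $z$ touches at most $a\,c(z)\le a/100$ spokes of other connectors. Hence \textsc{Embed} returns a scaffold or a weak separator. There are $M=O(h^2)$ rounds of $O(h^4)$ passes, and line~\ref{line:discard} takes one pass per connector.
\end{proof}

\section{Balanced Separators for Minor-Free Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Use the minor mode. While the current graph has a component with more than $3n/4$ vertices, apply Theorem~\ref{thm:core} to that component. If it returns a scaffold, Lemma~\ref{lem:scaffold} gives a minor model. Otherwise remove the weak separator. The large component shrinks by a factor $1-\gamma$ each time, so there are $O(1)$ calls. Each call removes $O(\sqrt{Ms})=O(\sqrt{\beta n})$ vertices.
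\end{proof}

\section{Balanced Separators for Induced-Minor-Free Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:induced}]
Run the same procedure in the induced mode. Every call is made on a connected induced subgraph with at least two vertices, so $s\le4m$ in that call.
\end{proof}

\begin{proof}[Proof of the upper bound in Corollary~\ref{cor:rig}]
Let $G$ be the intersection graph of connected sets $R_x\subseteq V(G_0)$. Run the procedure in the induced mode for $K_h$, and suppose that it finds a scaffold of the graph prepared from $K_h$ in Section~\ref{sec:param}. Replace each set $X$ of the scaffold by $\bigcup_{x\in X}R_x$. Connected sets stay connected, sets that meet still meet, and sets that do not touch become disjoint. So we obtain a scaffold in $G_0$ in the minor mode. By Lemma~\ref{lem:scaffold}, $G_0$ has a $K_h$ minor, a contradiction. Hence the procedure returns a balanced separator of size $O(h\sqrt m)$.
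\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

In this subsection $h$ and $e$ have their original meaning. We count minors of an expander, as in~\cite{CN19,KN25}, and then blow the expander up.

There is a constant $\epsilon\in(0,1]$ such that, for every large even $\nu$, some $3$-regular graph $G_1$ on $\nu$ vertices satisfies $|N[A]\setminus A|\ge\epsilon|A|$ whenever $|A|\le\nu/2$~\cite{Bol88}. Obtain $G_t$ from $G_1$ by replacing each vertex by a clique of size $t$ and each edge by a complete bipartite graph. It has at most $2\nu t^2$ edges.

\paragraph{Every balanced separator of $G_t$ has more than $\epsilon\nu t/20$ vertices.}
Let $|S|\le\epsilon\nu t/20$. Let $S'$ consist of the vertices of $G_1$ whose cliques lie inside $S$, so that $|S'|\le\epsilon\nu/20$. By expansion, any union of components of $G_1-S'$ with at most $\nu/2$ vertices has at most $\nu/20$ vertices. So the components cannot all have at most $\nu/2$ vertices, since some union of them would then have size in $(\nu/20,\nu/10]$. Hence one component has more than $\nu/2$ vertices, and the others have at most $\nu/20$ in total. The large one has at least $0.9\nu$ vertices. It gives a component of $G_t-S$ with at least $0.9\nu t-|S|>3\nu t/4$ vertices.

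\paragraph{A triangle-free induced minor of $G_t$ is a minor of $G_2$.}
Each of the $\nu$ cliques meets at most two branch sets. All vertices of a clique have the same closed neighborhood, so each branch set needs at most one of them. The model therefore fits in a copy of $G_2$.

\paragraph{Choosing $H$.}
We find an even $\nu=\Theta(\beta)$ with $\nu\le\beta/2$, and a bipartite $H$ with $h$ vertices and at most $e$ edges that is not a minor of $G_2$. If $\beta=O(h)$, take $2\nu<h$ and let $H$ be edgeless. So assume that $\beta/h$ exceeds a large constant. Then $h_0=\min\{h,\lfloor e/2\rfloor\}$ is at least $1000$. Let $e_0=\min\{e,\lfloor h_0^2/20\rfloor\}\ge2h_0$ and
\[
\Phi=e_0\log\frac{h_0^2}{5e_0}.
\]
We have $\Phi=\Omega(\beta)$. For $e\ge2h$ this is immediate, since $h_0=h$ and $e_0=\Theta(e)$. For $e<2h$ it holds because $\Phi=\Omega(e\log e)$ and $\beta\le e\log e+O(h)$.

A fixed balanced bipartition of $h_0$ labeled vertices carries $\binom{\lfloor h_0^2/4\rfloor}{e_0}\ge2^\Phi$ bipartite graphs with $e_0$ edges. The expression for $\Phi$ is increasing in $e_0$ up to $h_0^2/20$, so $\Phi\ge2h_0\log(h_0/10)\ge\frac43h_0\log h_0$. These graphs therefore form at least $2^\Phi/h_0!\ge2^{\Phi/4}$ isomorphism classes. On the other hand, $G_2$ has $2\nu$ vertices and $7\nu$ edges, so it has at most $2^{2\nu}3^{7\nu}\le2^{14\nu}$ minors. Choose $\nu$ with $14\nu<\Phi/4$. Then one of the bipartite graphs is not a minor of $G_2$, and we pad it with isolated vertices to get $H$.

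Now $G_1$ proves item~2, and $G_t$ with $t=\lfloor\sqrt{m/(2\nu)}\rfloor\ge1$ proves item~1.\qed

\medskip
The same graphs show that Corollary~\ref{cor:rig} is optimal. Indeed, $G_t$ is a region intersection graph over the $1$-subdivision of $G_1$: use $t$ copies of the closed neighborhood of each original vertex. This subdivision has $3\nu$ edges, so it is $K_h$-minor-free if $3\nu<\binom h2$. Take such a $\nu=\Theta(h^2)$ and the same $t$ as above.

\section{Computing a Scaffold from a Connector System}\label{sec:embed}

We prove Lemma~\ref{lem:embed} using the following algorithmic form of the hitting walks of~\cite{CLS26,Lin26}. Its proof is in Section~\ref{sec:walk}.

\begin{lemma}\label{lem:walk}
Let $w$ be admissible, and let $U$ be a connected set with no heavy vertex. Let $A_0\subseteq U$ have size at least $a/2$, and let $A_1,\dots,A_t\subseteq U$ be disjoint sets of size at least $\alpha\ge a/2$. Let $1\le q\le t$. In $O(2^q)$ passes one can find one of the following:
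\begin{enumerate}
\item a \emph{sparse cut}: a set $S'\subseteq U$ and a union $R$ of components of $G[U]-S'$ with $a/4\le|R|\le|U|/2$ and $|S'|\le2w(R)/\ell$;
\item a walk in $G[U]$ that starts in $A_0$, meets at least $q$ of the sets $A_1,\dots,A_t$, and has length
\[
O\Bigl(\ell\Bigl(q\log\frac{2n}{t\alpha}+\log M\Bigr)\Bigr).
\]
\end{enumerate}
The constant in the length bound does not depend on $C_1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
We maintain a set $S$, initially $S_0$, and the largest component $U$ of $G-S$. As soon as $|U|\le(1-\gamma)n$, we return $S$. Until then $|U|>n/2$, so $U$ only shrinks as $S$ grows.

We also maintain a scaffold of $H[V']$, where $V'$ is an initially empty set of non-isolated vertices. Each $u\in V'$ \emph{owns} $r$ connectors, whose roots lie in $C_u$. Initially the terminals in $U_0$ are \emph{live}. A terminal dies when it leaves $U$ or when we kill it. A connector is \emph{fresh} if it has never been owned, and \emph{healthy} if it has at least $b/2$ live terminals. The invariants are:
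\begin{itemize}
\item[(I1)] $U$ touches no hull.
\item[(I2)] The spoke of a live terminal touches no hull, except that of the owner of its connector.
\end{itemize}

\paragraph{One attempt.}
First remove from $V'$ every vertex that owns fewer than $rb/4$ live terminals, and delete all sets of the scaffold indexed by it. This only shrinks hulls, so the invariants persist. If now $|V'|=h'$, go to the last step below. Otherwise choose a non-isolated $u\notin V'$. Claim a fresh healthy connector, called the \emph{hub}, and let $A_0$ be its set of live terminals. Then do the following.
\begin{itemize}
\item[(a)] While $j<r$ connectors have been claimed, apply Lemma~\ref{lem:walk} with $q=\min\{k,r-j\}$. The sets $A_i$ are the live terminals of the unclaimed fresh healthy connectors, one set per connector. Claim $q$ connectors whose sets the walk meets.
\item[(b)] While $t\ge1$ neighbors of $u$ in $V'$ are unmarked, apply Lemma~\ref{lem:walk} with $q=\min\{k,t\}$. The sets $A_i$ are the live terminals owned by these neighbors, one set per neighbor. Mark $q$ neighbors whose sets the walk meets.
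\end{itemize}
If a call returns a sparse cut, add $S'$ to $S$, release all claims and marks, and start a new attempt. We show below that at least $M/4$ unclaimed fresh healthy connectors are always available.

\paragraph{The walks are short.}
In (a) we have $t\ge M/4$ and $\alpha=b/2$, so $n/(t\alpha)=O(1)$. As $\log M=O(k)$, each of the at most $\lceil r/k\rceil$ walks has length $O(\ell k)$. In (b) we have $\alpha=rb/4$, so $n/(t\alpha)=O(h'/t)$. There are at most $\Delta/k+1$ such walks. Since $q\log(4h'/t)\le\sum_{i=t-q+1}^t\log(4h'/i)$, their total length is
\[
O\Bigl(\ell\Bigl(\sum_{i=1}^\Delta\log\frac{4h'}i+\Delta+k\Bigr)\Bigr)=O\Bigl(\ell\Bigl(\Delta\log\frac{4h'}\Delta+k\Bigr)\Bigr).
\]
So all the walks together have length $O(\ell r)$, with a constant independent of $C_1$. We fix $C_1$ so that this total is at most $rL$.

\paragraph{Inserting $u$.}
Suppose that all calls return walks. Let $C_u$ be the union of the walks, the spokes of their starting terminals, and, for each claimed connector other than the hub, the spoke of one of its live terminals on a walk. Each walk is joined to the root of the hub, so $C_u$ is connected. It contains the roots of all claimed connectors, which $u$ now owns. For each neighbor $v\in V'$, let $P_{uv}$ be the spoke of a live terminal that is owned by $v$ and lies on a walk. Then $P_{uv}$ meets $C_u$ and $C_v$. By (I1) and (I2), $C_u$ touches no old hull, and $P_{uv}$ touches no old hull except $\hull_v$. So adding $u$ as the last vertex gives a scaffold.

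There are at most $r+\Delta$ walks. Cut them greedily into subwalks of length at most $L$ that cover their vertices. This gives at most $2r+\Delta$ subwalks. Together with at most $2(r+\Delta)$ spokes, they cover $\hull_u$ by at most $5r$ \emph{pieces}. If a piece is an obstruction, return it. Otherwise kill every live terminal that is not owned by $u$ and whose spoke touches $\hull_u$, and add $\Gamma(\hull_u)\cap U$ to $S$. This restores (I1) and (I2).

Each subwalk kills at most $b/100$ terminals, and each spoke kills at most $b/100$ terminals of other connectors. Only the spokes $P_{uv}$ can kill terminals of their own connectors. So the number of terminals killed is at most
\begin{equation}\label{eq:kill}
5r\cdot\frac b{100}+\Delta b\le\frac{rb}8.
\end{equation}
Each piece $P$ satisfies $|\Gamma(P)\cap U|\le11L$, so $S$ gains at most $55rL$ vertices.

\paragraph{There are fewer than $2h'$ insertions.}
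Define the \emph{deficit} as $Mb$ minus the number of live terminals. While the algorithm runs, fewer than $\gamma n\le Mb/32$ terminals lie outside $U$. By Definition~\ref{def:system} and~\eqref{eq:kill}, after at most $2h'$ insertions the deficit is at most
\[
\frac{Mb}{32}+\frac{Mb}{32}+2h'\cdot\frac{rb}8=\frac{Mb}8.
\]
Each removal from $V'$ accounts for a deficit of at least $3rb/4$ on its own $r$ connectors, which are never claimed again. So there are at most $M/(6r)=2h'/3$ removals. After $2h'$ insertions we would have $|V'|>h'$, which is impossible.

It follows that at most $2h'r=M/2$ connectors are claimed or have ever been owned. At most $M/4$ connectors are unhealthy, since each accounts for a deficit above $b/2$. This leaves the promised $M/4$ connectors. The argument is an induction, as the deficit bound uses~\eqref{eq:kill} only for insertions already made.

\paragraph{The last step.}
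When $|V'|=h'$, there are at least $M/4\ge h$ fresh healthy connectors. Choose one for each isolated vertex of $H$. If the roots of two of them touch, then the spoke of any live terminal of one touches at least $b/2$ live spokes of the other, and we return this obstruction. Otherwise use the roots as the sets $C_u$ of the isolated vertices. By (I2) they touch no hull, so we have a scaffold of $H$.

\paragraph{Size and time.}
After a sparse cut, either we stop or the new $U$ avoids $R$, because $|R|\le n/2$. So the sets $R$ are disjoint. Hence there are at most $4n/a=O(M)$ sparse cuts, of total size at most $10s/\ell$. Altogether $|S|\le25s/\ell+110h'rL=O(\sqrt{Ms})$.

There are $O(M)$ attempts. Each makes $O(r)$ calls of $O(2^k)=O(h)$ passes, which gives $O(h^4)$ passes. Testing one piece takes one pass per connector, and there are $O(rh')=O(M)$ pieces in total. This takes another $O(M^2)=O(h^4)$ passes.
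\end{proof}

\subsection{Proof of Lemma~\ref{lem:walk}}\label{sec:walk}

All distances here are taken in $G[U]$. Write $\med f$ for a median of $f$ on $U$, and let $\lambda(x)=3\ell\log(10n/x)$. We begin with a region-growing argument in the style of Leighton and Rao~\cite{LR99}.

\begin{lemma}\label{lem:sweep}
Let $f$ be Lipschitz on $G[U]$. One pass either finds a sparse cut or certifies that every $A\subseteq U$ with $|A|\ge a/4$ satisfies
\[
\max_Af\ge\med f-\lambda(|A|)\qquad\text{and}\qquad\min_Af\le\med f+\lambda(|A|).
\]
\end{lemma}
\begin{proof}
Let $W(\theta)=w(\{f\le\theta\})$. The values of $f$ span at most $10s$, so one pass can search for an integer $\theta$ such that
\[
|\{f\le\theta\}|\ge a/4,\qquad\theta+3\ell<\med f,\qquad W(\theta+3\ell)\le2W(\theta).
\]
Suppose that $\theta$ exists. As no vertex is heavy, the level cuts in $(\theta+\ell,\theta+2\ell)$ lie in $\{\theta<f\le\theta+3\ell\}$, a set of weight at most $W(\theta)$. Lemma~\ref{lem:level} gives one with $|S_\tau|\le2W(\theta)/\ell$. The set $R=\{f<\tau\}\setminus S_\tau$ contains $\{f\le\theta\}$ and is contained in $\{f<\med f\}$. So we have a sparse cut.

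Suppose that no such $\theta$ exists, and that $\theta=\max_Af$ is below $\med f$. Let $j\ge0$ be the largest integer with $\theta+3\ell j<\med f$. Then
\[
5s\ge W(\theta+3\ell j)\ge2^jW(\theta)\ge2^j|A|s/n.
\]
Hence $\med f-\theta\le3\ell(j+1)\le\lambda(|A|)$. For the second inequality, apply the same argument to $-f$.
\end{proof}

\paragraph{The dynamic program.}
Form disjoint sets $D_1,\dots,D_q$, each the union of $\lfloor t/q\rfloor$ of the sets $A_1,\dots,A_t$. Each has size at least $\sigma=\lfloor t/q\rfloor\alpha$, where $\sigma\ge a/2$ and $q\sigma\ge t\alpha/2$. For $I\subseteq[q]$, define
\[
f_\varnothing(v)=d(A_0,v),\qquad f_I(v)=\min_{i\in I}\ \min_{u\in D_i}\bigl(f_{I\setminus\{i\}}(u)+d(u,v)\bigr).
\]
Then $f_I$ is Lipschitz, and $f_I(v)$ is the length of a walk from $A_0$ to $v$ that meets $D_i$ for every $i\in I$. Each $f_I$ is a shortest-path computation with starting labels on disjoint sets. Its values span at most $10s$, so it takes one pass after subtracting the smallest label.

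Apply Lemma~\ref{lem:sweep} to every $f_I$, and return any sparse cut that it finds. If there is none, return a walk attaining the minimum of $f_{[q]}$. It remains to bound $\med f_{[q]}$.

\paragraph{Averaging over subsets.}
For $i\notin J$, let $\mu_{J,i}$ be a median of $f_J$ on $D_i$. Since $y!\ge(y/3)^y$,
\[
\Lambda(y):=\frac1y\sum_{x=1}^y\lambda(x\sigma/2)\le3\ell\log\frac{60n}{y\sigma}.
\]
Fix $J$ with $|J|=j<q$, and let $\mu$ be the $x$-th largest of the numbers $\mu_{J,i}$. Then $f_J\ge\mu$ on at least half of each of $x$ disjoint sets $D_i$. So Lemma~\ref{lem:sweep} gives $\mu\le\med f_J+\lambda(x\sigma/2)$. Averaging over $x$,
\begin{equation}\label{eq:up}
\frac1{q-j}\sum_{i\notin J}\mu_{J,i}\le\med f_J+\Lambda(q-j).
\end{equation}
Next fix $I$ with $|I|=j+1$, and let $\mu$ be the $x$-th smallest of the numbers $\mu_{I\setminus\{i\},i}$. Since $f_I\le f_{I\setminus\{i\}}$ on $D_i$, we have $f_I\le\mu$ on at least $x\sigma/2$ vertices. So $\mu\ge\med f_I-\lambda(x\sigma/2)$, and
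\begin{equation}\label{eq:down}
\med f_I\le\frac1{j+1}\sum_{i\in I}\mu_{I\setminus\{i\},i}+\Lambda(j+1).
\end{equation}
Let $m_j$ be the average of $\med f_J$ over all $J$ of size $j$. Average~\eqref{eq:up} over $J$ and~\eqref{eq:down} over $I$. In both cases the $\mu$-term becomes the average of $\mu_{J,i}$ over all pairs with $|J|=j$ and $i\notin J$. Hence
\[
m_{j+1}\le m_j+\Lambda(q-j)+\Lambda(j+1).
\]
Since $f_\varnothing=0$ on $A_0$, we have $m_0\le\lambda(a/2)=O(\ell\log M)$. Summing over $j$ gives
\[
\med f_{[q]}=m_q\le m_0+2\sum_{y=1}^q\Lambda(y)\le O(\ell\log M)+6\ell q\log\frac{360n}{t\alpha}.
\]
As $t\alpha\le n$, this is the claimed bound.\qed

\section{Computing a Connector or a Balanced Separator}\label{sec:connector}

The proof of Lemma~\ref{lem:connector} uses the lemma below, which is proved in Section~\ref{sec:center}. It is a variant of \cite[Theorem~3.4]{DRSW26} and of its randomized implementation \textsc{BallOrPair} in~\cite{LS26}. Our radius is larger by a factor $O(h)$, and in exchange the algorithm is deterministic. Let $g=\lfloor n/(10h)\rfloor$, which is positive because $n\ge1000M$.

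\begin{lemma}\label{lem:center}
Let $w$ be admissible. Let $G'$ be a connected induced subgraph of $G$ with at least $0.9n$ vertices and with edge lengths at most $\eta$. In $O(h^2)$ passes one can find one of the following:
\begin{enumerate}
\item a scaffold of $H$;
\item a \emph{far pair}: two sets of size at least $g$ at distance more than $\eta$ in $G'$;
\item a \emph{center}: a vertex $x$ with $|B_{G'}(x,20h\eta)|\ge n/2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:connector}]
Let $S_1$ be the set of heavy vertices and let $G^*=G-S_1$. Distances are taken in $G^*$, whose edges have length at most $2\ell\le L/2$. If we find a vertex with at least $a$ vertices of $Y$ within distance $11L$, then its shortest-path tree gives the required connector.

Let $b=100a$. We construct connected \emph{cores} $X_1,\dots,X_M$ in $G^*$, radii $\rho_i\in[4L,5L]$, and terminal sets $Z_i$. After $j$ cores, let $Y_j=Y\setminus(S_1\cup Z_1\cup\dots\cup Z_j)$. For a set $X$, let $\rho(X)$ be the $b$-th smallest of the distances $d(X,y)$ with $y\in Y_j$, or $\infty$ if there is none. The next core will have radius $\rho_{j+1}=\rho(X_{j+1})$, and $Z_{j+1}$ will consist of $b$ vertices of $Y_j$ closest to $X_{j+1}$. On $V(G^*)$ define
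\[
\phi(v)=\max\Bigl\{0,\ \max_{i\le j}\bigl(\rho_i-d(X_i,v)\bigr)\Bigr\},\qquad F=\{\phi\ge L\}.
\]
The function $\phi$ is Lipschitz and vanishes on $Y_j$. At most $0.01n+Mb\le0.11n$ vertices of $G^*$ lie outside $Y_j$. So Lemma~\ref{lem:level}, applied to the interval $(0,L)$, gives a set $S_\phi$ of size at most $10s/L$ such that
\begin{equation}\label{eq:phi}
\text{every component of $G^*-S_\phi$ avoids $F$ or has at most $0.11n$ vertices.}
\end{equation}

\paragraph{Finding the next core.}
We maintain a set $S_2$, initially empty. Let $U$ be the largest component of $G^*-F-S_2$. If $|U|\le0.9n$, then by~\eqref{eq:phi} every component of $G-S_1-S_2-S_\phi$ has at most $0.9n$ vertices, and we return $S_1\cup S_2\cup S_\phi$. Otherwise apply Lemma~\ref{lem:center} to $G[U]$ with $\eta=hL$. If it gives a scaffold, return it.

If it gives a far pair $(A,A')$, apply Lemma~\ref{lem:level} to $d_{G[U]}(A,\cdot)$ and the interval $(0,\eta)$. Add the resulting cut, of size at most $10s/\eta$, to $S_2$, and try again. The set $U$ then loses all of $A$ or all of $A'$. Since $F$ and $S_2$ only grow, this happens $O(h)$ times in the whole run. Thus $|S_2|=O(s/L)$, and any set returned above is a weak separator.

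If it gives a center $x$, consider the connected sets $X^t=B_{G[U]}(x,t)$ for $t=0,2\ell,4\ell,\dots$. Once $t\ge20h\eta$, the set $X^t$ contains at least $0.39n\ge b$ vertices of $Y_j$, so $\rho(X^t)=0$. Hence $O(h^2)$ passes find the least $t$ with $\rho(X^t)\le5L$. If $t=0$, then $x$ gives the required connector. Otherwise every vertex of $X^t$ is within $4\ell\le L$ of $X^{t-2\ell}$, so $\rho(X^t)\ge\rho(X^{t-2\ell})-L>4L$. We take $X_{j+1}=X^t$.

Each core avoids the set $F$ of its own round. Therefore
\begin{equation}\label{eq:sep}
d(X_i,X_j)>3L\qquad(i\ne j).
\end{equation}

\paragraph{The provisional system.}
Suppose that all $M$ cores are found. Connector $j$ has terminal set $Z_j$. Its tree is a rooted spanning tree of $G[X_j]$ together with a shortest-path forest grown from $X_j$. So for $z\in Z_j$ we have $Q_z\subseteq O_z\cup X_j$, where $O_z$ is a shortest path from $z$ to $X_j$ and has length at most $5L$.

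Let $S_0=S_1\cup S_\phi$ for the final $\phi$, and let $U_0$ be the largest component of $G-S_0$. If $|U_0|\le0.9n$, return $S_0$. Otherwise $U_0$ avoids $F$ by~\eqref{eq:phi}. Since $N[X_j]\subseteq F\cup S_1$, the set $U_0$ touches no core. Hence $|\Gamma(Q_z)\cap U_0|\le w(O_z)\le5L$, and we have a connector system. Run \textsc{Embed} on it. If it gives a scaffold or a weak separator, return that.

\paragraph{An obstruction gives a connector.}
Let $z\in Z_j\cap U_0$ and $i\ne j$. If $O_z$ touched $X_i$, then
\[
d(z,X_i)+d(X_i,X_j)\le5L+4\ell\le6L.
\]
But both terms exceed $3L$, the first because $z\notin F$ and the second by~\eqref{eq:sep}. So $O_z$ touches no core other than $X_j$. Also, the cores do not touch each other or $U_0$.

Consequently an obstruction of either kind contains a walk of length at most $5L$ in $G^*$ that touches $O_z$ for more than $b/100=a$ terminals $z$. These terminals lie in $Y$ and are within $5L+2\ell+5L\le11L$ of the first vertex of that walk. This gives the required connector.

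We call Lemma~\ref{lem:center} at most $M+O(h)=O(h^2)$ times, spend $O(h^2)$ further passes per core, and call \textsc{Embed} once. The total is $O(h^4)$ passes.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:center}}\label{sec:center}

All distances and neighborhoods are taken in $G'$. We use the induced notion of touching, so that any scaffold we find is valid in both modes. It suffices to find a \emph{dense ball}, meaning a ball of radius at most $19h\eta$ with at least $g$ vertices. Indeed, either $g$ vertices are at distance more than $\eta$ from this ball, which gives a far pair, or the ball's midpoint is a center.

Let $\lambda_j=2(h+1-j)\eta$ and $D_j=(2h+2+3j)\eta$. After $j$ stages, $0\le j\le h$, we have connected sets $X_1,\dots,X_j$ that pairwise do not touch, and a set $Z$ with $|Z|\ge|V(G')|-3jg\ge6hg$. For all $z\in Z$ and $i\le j$:
\begin{itemize}
\item[(A)] $d(z,X_i)\ge\lambda_j$;
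\item[(B)] there is a path $\pi_{z,i}$ from $z$ to $N[X_i]$, of length at most $D_j$, that avoids $N[X_{i'}]$ for all $i'\ne i$.
\end{itemize}
For each $i$ we take the paths $\pi_{z,i}$ from one shortest-path forest, grown from $N[X_i]$ in $G'-\bigcup_{i'\ne i}N[X_{i'}]$. Thus only the last vertex of $\pi_{z,i}$ lies in $N[X_i]$. Initially $Z=V(G')$.

\paragraph{Step 1: One stage.}
Let $j<h$, and let $F$ be the set of vertices within two edges of $X_1\cup\dots\cup X_j$. By (A),
\[
d(Z,F)\ge\lambda_j-2\eta=\lambda_{j+1}>\eta.
\]
So vertices of $Z$ in different components of $G'-F$ are at distance more than $\eta$. As $|Z|\ge3g$, either grouping the components gives a far pair, or one component $K$ contains all but fewer than $g$ vertices of $Z$.

Choose $y_1\in K$, let $f=d_K(y_1,\cdot)$, and list the vertices $y_1,y_2,\dots$ of $K$ by nondecreasing $f$. For $z\in Z\cap K$, let $t(z)$ be the least $t$ such that
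\[
f(y_t)\ge f(z)-\lambda_j\qquad\text{or}\qquad N[y_t]\text{ meets }\pi_{z,i}\text{ for some }i\le j.
\]
These values take $O(h)$ passes: label each vertex by the least $t$ for which it lies in $N[y_t]$, and propagate minima through each forest. Let $t^*$ be the $g$-th smallest of the values $t(z)$, and let $A=\{z:t(z)\le t^*\}$. If $t^*=1$, then $A\subseteq B(y_1,D_j+\eta)$, which is a dense ball. Otherwise set $X_{j+1}=\{y_1,\dots,y_{t^*-1}\}$. This set is connected, and it touches no earlier $X_i$.

We claim that every $z\in A$ has a path to $X_{j+1}$ of length at most $D_j+2\eta$ that avoids $N[X_1\cup\dots\cup X_j]$. There are two cases.
\begin{itemize}
\item If $f(z)\le f(y_{t^*})+\lambda_j$, follow a shortest path in $K$ towards $y_1$ until $f$ drops below $f(y_{t^*})$. This reaches $X_{j+1}$ within length $\lambda_j+\eta$.
\item Otherwise some $\pi_{z,i}$ has a vertex $v\in N[y_t]$ with $t\le t^*$. Since $y_t\notin F$, we have $v\notin N[X_i]$, so $v$ is not the last vertex of $\pi_{z,i}$. Follow $\pi_{z,i}$ to $v$ and step to $y_t$. If $t=t^*$, take one more edge towards $y_1$ in $K$.
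\end{itemize}

If at least $g$ vertices are at distance more than $\eta$ from $A$, we have a far pair. Otherwise delete from $Z$ those vertices, the vertices outside $K$, and the vertices with $t(z)<t^*$. Fewer than $3g$ vertices are deleted.

Let $z$ remain in $Z$. Since $t(z)\ge t^*$, the paths $\pi_{z,i}$ avoid $N[X_{j+1}]$, and $d_K(z,X_{j+1})>\lambda_j$. A path from $z$ that leaves $K$ meets $F$, so it has length at least $\lambda_{j+1}$. This proves (A). A path of length at most $\eta$ from $z$ to $A$ avoids $F$. Continuing it by the path of the claim proves (B) for $i=j+1$.

\paragraph{Step 2: The scaffold.}
Suppose that all $h$ stages finish. Extend each $\pi_{z,i}$ by one edge into $X_i$. It now has length at most $(5h+3)\eta$, and it still touches no other $X_{i'}$. Greedily choose $z_1,\dots,z_h\in Z$ at pairwise distance more than $(10h+7)\eta$. Either one of the balls of this radius around the chosen vertices is dense, or the choice succeeds because $|Z|\ge hg$. Paths that start at different $z_u$ then do not touch.

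Identify $V(H)$ with $[h]$. Let $C_u=X_u$, and let $P_{uv}=\pi_{z_u,u}\cup\pi_{z_u,v}$ for each edge $uv$ with $v<u$. The hull of $v$ is contained in $X_v\cup\bigcup_{i\le v}\pi_{z_v,i}$. For $u>v$, this set touches neither $X_u$ nor any $P_{uv'}$ with $v'\ne v$. So we have a scaffold of $H$. Each stage takes $O(h)$ passes, and so does Step~2.\qed

\end{document}
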